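\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\title{Finite blocking property, rationality and pure periodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\S}{\mathcal S}
\renewcommand{\P}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\hS}{\widehat{\mathcal S}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Dir}{\operatorname{Dir}}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}

\begin{document}
\maketitle

\begin{abstract}
\noindent We classify the compact flat surfaces, with arbitrary cone angles, that have the finite blocking property. Such a surface must have finite rotational holonomy, and for its translation cover the following are equivalent: finite blocking, pure periodicity, and being a branched covering of a torus. This answers Monteil's question on purely periodic surfaces, and shows that no irrational polygon has the finite blocking property. On every other flat surface, the finitely blocked pairs form a set of Hausdorff dimension at most $2$, and this bound is attained. We also prove that in every irrational polygon almost every point illuminates everything outside a set of dimension zero.
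\end{abstract}

\section*{Introduction}

A {\em flat surface} is a compact connected oriented surface $\S$, with a nonempty finite subset $\Sigma$ and a Euclidean metric on $\S^\circ=\S\setminus\Sigma$, such that each point of $\Sigma$ is the tip of a Euclidean cone. The cone angles are arbitrary positive numbers. A {\em geodesic} is a nonconstant straight segment that meets $\Sigma$ at most at its ends. The basic example is the double of a polygon, whose geodesics project to the billiard trajectories.

Parallel transport along the loops of $\S^\circ$ defines a subgroup of $SO(2)$. We call $\S$ {\em rational} if this group is finite, and {\em irrational} otherwise. A rational surface has a canonical finite branched cover $\hS$ on which parallel transport is trivial. Thus $\hS$ is a translation surface, and $\hS=\S$ if $\S$ is already one.

A pair $(O,A)\in\S\times\S$ is {\em blocked} if some finite subset of $\S\setminus\{O,A\}$ meets all geodesics from $O$ to $A$. The surface has the {\em finite blocking property} if all pairs are blocked. A translation surface is {\em purely periodic} if, in the direction of any closed regular geodesic, it decomposes into cylinders with commensurable widths (circumferences).\\

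Monteil proved that a translation surface with the finite blocking property is purely periodic \cite[Theorem 1]{Mo2}. He asked whether a purely periodic surface must be a torus branched covering. He obtained a positive answer for Veech surfaces \cite{Mo1}, in genus two \cite{Mo2}, and when the closed regular geodesics generate the homology \cite{Mo3}. Leli\`evre, Monteil and Weiss \cite{LMW} later proved that the translation surfaces with the finite blocking property are the torus branched coverings. Their argument uses the pure periodicity of {\em every} surface in an orbit closure, so it does not answer that question. Apisa and Wright \cite{AW} then described the blocked pairs of all translation surfaces and of rational polygons.

These classifications all assume rationality. The problem makes sense for every polygon (see \cite{Gu1,Gu2}, where the property is called {\em security}), but the action of $GL^+(2,\R)$ is then no longer available. We know of no earlier result on blocking that covers all irrational polygons.\\

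We remove the rationality assumption from Monteil's theorem, weaken its blocking assumption to the optimal one in terms of dimension, and prove its converse. After the preliminaries of Section 1, we obtain in Section 2:\\

{\bf Theorem \ref{th-main}.} {\em For a flat surface $\S$, the following are equivalent:
\begin{enumerate}
\item $\S$ has the finite blocking property;
\item the set of blocked pairs has Hausdorff dimension greater than $2$ in $\S\times\S$;
\item $\S$ is rational and $\hS$ is purely periodic;
\item $\S$ is rational and $\hS$ is a torus branched covering.
\end{enumerate}
The number $2$ cannot be lowered.}\\

For rational surfaces, the equivalence of 1, 2 and 4 and the sharpness come from \cite{LMW,AW}. The new parts are the whole irrational case and the implication $3\Rightarrow4$. Section 3 contains two consequences.\\

{\bf Theorem \ref{th-polygon}.} {\em In an irrational polygon, the blocked pairs form a set of Hausdorff dimension at most $2$. A simply connected polygon has the finite blocking property if and only if it is tiled, by reflections, with copies of a rectangle, of a triangle with angles $(\frac\pi4,\frac\pi4,\frac\pi2)$, or of a triangle with angles $(\frac\pi6,\frac\pi3,\frac\pi2)$.}\\

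{\bf Theorem \ref{th-light}.} {\em In an irrational polygon or flat surface, for almost every point $O$, the points $A$ such that $(O,A)$ is blocked form a set of Hausdorff dimension $0$. In particular, so do the points that $O$ does not illuminate.}\\

In the irrational case we use the angular Fourier analysis of Forni and Moll \cite{FM}, and an energy inequality from OpenAI's recent proof that irrational triangular billiards are ergodic \cite{OA}. We need ergodicity for all irrational flat surfaces, and the Appendix gives a complete proof, adapted from \cite{OA}. Ergodicity produces geodesics between two open sets. The main analytic work of Section 2 is to produce them between two {\em points}.

\section{Background}

\subsection{Stability}

A {\em polygon} $\P$ is a compact connected plane region bounded by finitely many disjoint simple polygonal curves. It is {\em rational} if the linear parts of the reflections in its sides generate a finite group. The rotations in this group are the parallel transports of the double of $\P$. So $\P$ is rational exactly when its double is. The next lemma is standard (compare \cite{Mo1,Gu1}).

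\begin{lem}\label{lem-cover}
Let $\pi$ be the map $\hS\to\S$, or the projection of a double onto its polygon. A pair $(O,A)$ is blocked if and only if all pairs in $\pi^{-1}(O)\times\pi^{-1}(A)$ are blocked.
\end{lem}

\begin{proof}
The preimage of a blocking set blocks all pairs of lifts. Conversely, project the blocking sets of all pairs of lifts and delete $O$ and $A$. The resulting set blocks $(O,A)$, because each trajectory from $O$ to $A$ contains one whose interior avoids $O$ and $A$.
\end{proof}

Since $\pi$ is piecewise isometric, images and preimages under $\pi\times\pi$ keep their Hausdorff dimension.

\subsection{Translation surfaces}

A {\em torus branched covering} is a translation surface with a branched covering onto a flat torus that is a translation in charts. Equivalently, the holonomy vectors $\hol(\gamma)$, $\gamma\in H_1(\S,\Z)$, form a lattice in $\R^2$.

\begin{prop}\label{prop-known}
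Let $\S$ be a translation surface.
\begin{enumerate}
\item[(a)] {\em \cite{Mo1,Mo2}} If $\S$ is a torus branched covering, it has the finite blocking property. If it has the finite blocking property, it is purely periodic.
\item[(b)] {\em \cite[Theorem 1.2 and Section 3.1]{AW}, using \cite{EFW}.} If $\S$ is not a torus branched covering, there are a finite set $F\subset\S$ and a branched covering $\pi$ from $\S$ to a half-translation surface such that each blocked pair $(O,A)$ satisfies $O\in F$, $A\in F$ or $\pi(O)=\pi(A)$.
\item[(c)] {\em \cite{Ma}} The directions of the closed regular geodesics are dense in the circle.
\end{enumerate}
\end{prop}

\subsection{Orbit closures}

An {\em affine invariant submanifold} $\LL$ of a stratum is a properly immersed connected suborbifold, given in period coordinates by real linear equations. Let $k(\LL)$ be the smallest field over which these equations can be written. Let $E\subset H^1(\cdot,\mathbb C)$ be the image of the tangent bundle of $\LL$ in absolute cohomology. This is a flat subbundle. Its fibres are defined over $k(\LL)$ and contain the two coordinates of $\hol$.

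\begin{prop}\label{prop-closure}\
\begin{enumerate}
\item[(a)] {\em \cite{EM,EMM}} Each $GL^+(2,\R)$-orbit closure in a stratum is an affine invariant submanifold. Each closed invariant set is a finite union of those.
\item[(b)] {\em \cite[Theorem 1.5]{Wr1}} The bundle $E$ has no nonzero proper flat subbundle.
\item[(c)] {\em \cite[Theorem 1.9]{Wr2}} If a surface of $\LL$ decomposes into parallel cylinders of widths $w_1,\dots,w_r$, then $k(\LL)\subset\Q(w_2/w_1,\dots,w_r/w_1)$.
\end{enumerate}
\end{prop}

Neither of these two propositions is used for irrational surfaces.

\subsection{Analysis on the unit tangent bundle}\label{sub-analysis}

Let $\S$ be any flat surface and let $\Theta$ be the sum of its cone angles. Let $M$ be the unit tangent bundle of $\S^\circ$. It has local coordinates $(x_1,x_2,\theta)$, the finite measure $d\mu=dx_1\,dx_2\,d\theta$, and two global, commuting, divergence-free vector fields
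$$X=\cos\theta\,\partial_1+\sin\theta\,\partial_2,\qquad Y=-\sin\theta\,\partial_1+\cos\theta\,\partial_2 .$$
Unmarked norms of functions are $L^2$ norms. For $T\ge1$ we put
$$\nabla_Tu=(T\,Xu,\;T^{-1}Yu),\qquad \nabla=\nabla_1 .$$
The letter $C$ denotes constants independent of $T$. The rotation of the fibres gives an orthogonal decomposition $u=\sum_{j\in\Z}u_j$ of any $u\in L^2(M)$. The {\em mode} $u_j$ has the local form $c(x_1,x_2)e^{ij\theta}$.

The following lemma is a variant of the estimate of \cite[Section 4]{OA}, with the same proof. It rests on identities from \cite{FM}.

\begin{lem}\label{lem-energy}
Let $u\in L^2(M)$ have compact support, with $Xu,Yu\in L^2(M)$. Then, for all $j\in\Z$ and $T\geq 1$,
$$\|\nabla u_j\|^2\le4\|Xu\|\,\|Yu\|\le2\|\nabla_Tu\|^2 .$$
\end{lem}

\begin{proof}
By mollification in charts we may assume $u$ smooth. Put $a=(X-iY)/2$ and $b=(X+iY)/2$. The operator $a$ raises the mode by one and $b$ lowers it by one. As $X$ and $Y$ commute and are skew-symmetric, $\langle Xu_n,Yu_n\rangle$ is real. Hence $\|au_n\|^2=\|bu_n\|^2=\frac14\|\nabla u_n\|^2$. Call this number $e_n$. Since $X=a+b$ and $-iY=a-b$,
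$$\operatorname{Re}\langle (Xu)_n,(-iYu)_n\rangle=\operatorname{Re}\langle au_{n-1}+bu_{n+1},\,au_{n-1}-bu_{n+1}\rangle=e_{n-1}-e_{n+1}.$$
Sum over $n=j+1,j+3,\dots$ and use $e_n\to0$. The Cauchy--Schwarz inequality gives $e_j\le\|Xu\|\,\|Yu\|$.
\end{proof}

For $z=(p,e)\in M$ and $w=(s,r)\in\R^2$, let $z+w$ be the parallel transport of $z$ along the segment issued from $p$ with vector $se+re^\perp$. It is defined when this segment avoids $\Sigma$. For fixed $w$, the map $z\mapsto z+w$ is a measure-preserving diffeomorphism between open sets of full measure, with inverse $z\mapsto z+(-w)$. Set
$$|w|_T=\sqrt{T^{-2}s^2+T^2r^2},\qquad \rho_T(z)=\inf\{|w|_T:\ z+w\text{ is not defined}\}.$$
On the ellipse $\{|w|_T<\rho_T(z)\}$ the exponential map is a local isometry. So
\begin{equation}\label{eq-add}
(z+w)+w'=z+(w+w')\quad\text{if $w$ and $w+w'$ lie in this ellipse.}
\end{equation}

\begin{lem}\label{lem-rho}
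The function $\rho_T$ is locally Lipschitz, and $|\nabla_T\rho_T|\le1$ almost everywhere. For $\delta>0$, the set $\{\rho_T\ge\delta\}$ is compact and $\mu\{\rho_T<\delta\}\le\pi\Theta\delta^2$.
\end{lem}

\begin{proof}
By \eqref{eq-add}, $\rho_T(z+w)\ge\rho_T(z)-|w|_T$ on the ellipse. By symmetry, $|\rho_T(z+w)-\rho_T(z)|\le|w|_T$ for small $w$. Rotating $z$ by a small angle $\alpha$ multiplies $\rho_T$ by $1+O_T(\alpha)$. This proves the first sentence. Compactness follows from $\rho_T(p,e)\le T\dist(p,\Sigma)$.

If $\rho_T(p,e)<\delta$, a geodesic goes from $p$ to $\Sigma$ whose vector $w$, in the frame $(e,e^\perp)$, satisfies $|w|_T<\delta$. Write $w=\ell(\cos\psi,\sin\psi)$, and let $\alpha$ be the angular coordinate of this geodesic at the cone point. The triple $(\alpha,\ell,\psi)$ determines $(p,e)$, and $\mu$ pulls back to $\ell\,d\ell\,d\psi\,d\alpha$. The range of $\alpha$ has length $\Theta$, and the ellipse $\{|w|_T<\delta\}$ has area $\pi\delta^2$.
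\end{proof}

We now smooth along these ellipses. Let $\varphi\ge0$ be a smooth function of integral $1$, compactly supported in the open unit disc. Given $\delta>0$, put
$$\varphi_T(s,r)=\delta^{-2}\varphi\Big(\frac{s}{\delta T},\frac{Tr}{\delta}\Big),\qquad
G_Tf(z)=\int\varphi_T(w)f(z+w)\,dw\quad\text{for } z\in\Omega_T=\{\rho_T>\delta\}.$$

\begin{lem}\label{lem-smooth}
For $f\in L^2(M)$, with $C$ depending only on $\varphi$ and $\delta$,
$$\|G_Tf-f\|_{L^2(\Omega_T)}+\|\nabla_TG_Tf\|_{L^2(\Omega_T)}\le C\sup_{|w|_T<\delta}\|f(\cdot+w)-f\|_{L^2(\Omega_T)}\le 2C\|f\| .$$
\end{lem}

\begin{proof}
By \eqref{eq-add}, derivatives can be moved onto the kernel (first for smooth $f$, then by density). Thus $\nabla_TG_Tf$ is given by the same integral with $\varphi_T$ replaced by $-(T\partial_s\varphi_T,T^{-1}\partial_r\varphi_T)$. This kernel has integral $0$, and its $L^1$ norm does not depend on $T$. So both functions to be estimated are integrals of $f(z+w)-f(z)$ against kernels of bounded $L^1$ norm. Minkowski's inequality concludes.
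\end{proof}

\section{Main result}

For $O,A\in\S^\circ$, each geodesic from $O$ to $A$ has an initial direction at $O$ and a final direction at $A$. Let $\Dir(O,A)$ be the set of these pairs of directions. It is a subset of a product of two circles. On an irrational surface and for most pairs, we show that this set is dense, whereas the geodesics through a given third point only account for a nowhere dense part of it.

\begin{prop}\label{prop-dense}
Let $\S$ be an irrational flat surface. Outside a set of pairs of Hausdorff dimension at most $2$, the set $\Dir(O,A)$ is dense.
\end{prop}

\begin{proof}
It suffices to work in $U\times V$, where $U$ and $V$ are open squares in charts of $\S^\circ$. Directions over $U$ and $V$ are measured in these charts.

Fix $\delta>0$ with $36\pi\Theta\delta^2\le\mu(M)/2$, and take $\varphi$ supported in the half-disc $s>0$. Let $G_T^\pm$ be the smoothing operators with kernels $\varphi_T(\pm w)$. Let $\chi_T=h(\rho_T)$, where $h$ is $0$ on $[0,3\delta]$, is $1$ on $[4\delta,\infty)$, and is affine in between. Define $Q_T^\pm f=\chi_TG_T^\pm f$. By Lemmas \ref{lem-rho} and \ref{lem-smooth}, this function has compact support and
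\begin{equation}\label{eq-Q}
\|Q_T^\pm f\|+\|\nabla_TQ_T^\pm f\|\le C\|f\| .
\end{equation}

\begin{description}
\item[Step 1] {\em A weighted count of the geodesics from $p$ to $q$.}

Put $\psi_T=\varphi_T*\varphi_T$. It has integral $1$ and is supported in $\{s>0,\ |w|_T<2\delta\}$. The adjoint of $Q_T^-$ is $g\mapsto\int\varphi_T(w)(\chi_Tg)(\cdot+w)\,dw$. So \eqref{eq-add} gives
\begin{equation}\label{eq-QQ}
Q_T^+(Q_T^-)^*g(z)=\chi_T(z)\int\psi_T(w)\,(\chi_Tg)(z+w)\,dw .
\end{equation}
For $g=1$, this function takes values in $[0,1]$ and equals $1$ where $\rho_T\ge6\delta$. By Lemma \ref{lem-rho}, its integral $c_T$ lies in $[\mu(M)/2,\mu(M)]$.

Let $(p,q)\in U\times V$. A geodesic $\gamma$ from $p$ to $q$ has an initial vector $v_\gamma$, whose norm is the length of $\gamma$. Parallel transport along $\gamma$ adds some angle $\alpha_\gamma$ to directions. Writing $R_\theta$ for the rotation by $\theta$, define a positive measure $\nu_T^{p,q}$ on $(\R/2\pi\Z)^2$ by
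$$\int\Phi\,d\nu_T^{p,q}=\sum_\gamma\int_0^{2\pi}\chi_T(p,\theta)\,\psi_T(R_{-\theta}v_\gamma)\,\chi_T(q,\theta+\alpha_\gamma)\,\Phi(\theta,\theta+\alpha_\gamma)\,d\theta .$$
Its Fourier coefficients are
$$K_T^{jk}(p,q)=\int e^{-ij\theta+ik\theta'}\,d\nu_T^{p,q}(\theta,\theta').$$
The pairs $(p,v_\gamma)$ that contribute lie in a compact subset of the domain of the local diffeomorphism $(p,v)\mapsto(p,\exp_pv)$. Hence the sum is locally finite, and $K_T^{jk}$ is bounded and continuous.

Fix $j$ and $k$. Define $L_T^+:L^2(M)\to L^2(U)$ and $L_T^-:L^2(M)\to L^2(V)$ by
$$L_T^+f(p)=\int_0^{2\pi}Q_T^+f(p,\theta)e^{-ij\theta}d\theta,\qquad L_T^-f(q)=\int_0^{2\pi}Q_T^-f(q,\theta)e^{-ik\theta}d\theta .$$
Apply \eqref{eq-QQ} to $g=F(q)e^{ik\theta}$ with $F\in L^2(V)$, and make the locally isometric change of variable $q=\exp_p(R_\theta w)$. We find that $K_T^{jk}$ is the integral kernel of $L_T^+(L_T^-)^*$. Moreover, Lemma \ref{lem-energy} and \eqref{eq-Q} give
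\begin{equation}\label{eq-H1}
\|L_T^+f\|_{H^1(U)}+\|L_T^-f\|_{H^1(V)}\le C\|f\| .
\end{equation}

{\em So $K_T^{jk}$ is the kernel of $L_T^+(L_T^-)^*$, where each of $L_T^\pm$ gains one derivative, uniformly in $T$.}

\item[Step 2] {\em Weak convergence.}

We claim that $\|(Q_T^\pm)^*g\|\to0$ as $T\to\infty$ if $g\in L^2(M)$ has mean zero. Indeed, the square of this norm is $\langle u_T,g\rangle$, where $u_T=Q_T^\pm(Q_T^\pm)^*g$. By \eqref{eq-Q}, $u_T$ is bounded in $L^2$ and $\|Xu_T\|\le C\|g\|/T$. Every weak limit point $u$ therefore satisfies $Xu=0$. By Theorem \ref{th-ergodic} of the Appendix, $u$ is constant. So $\langle u,g\rangle=0$, which proves the claim.

Let $g,g'\in L^2(M)$ have means $m(g),m(g')$. By the claim,
$$\langle Q_T^+(Q_T^-)^*g',g\rangle=c_T\,m(g')\overline{m(g)}+o(1).$$
Put $\kappa_T=c_T/\area(\S)^2$. Let $H_T=K_T^{00}-\kappa_T$ if $j=k=0$, and $H_T=K_T^{jk}$ otherwise. For squares $U'\subset U$ and $V'\subset V$, take $g=\mathbf 1_{U'}e^{ij\theta}$ and $g'=\mathbf 1_{V'}e^{ik\theta}$ above.

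{\em We obtain that the integral of $H_T$ over any product of squares $U'\times V'$ tends to $0$.}

\item[Step 3] {\em Convergence for measures of dimension greater than $2$.}

Partition $U$ and $V$ into their $4^n$ half-open dyadic squares of generation $n$. Let $P_n$ be the operator that averages over these squares. Put $D_0=P_0$ and $D_n=P_n-P_{n-1}$. The projection $D_n$ has rank at most $4^n$. By the Poincar\'e inequality and \eqref{eq-H1}, the operator $D_nL_T^\pm$ has norm at most $C2^{-n}$.

Let $H_T^{n,l}=(D_n\otimes D_l)H_T$ and $N=\max(n,l)$. Apart from a bounded constant when $n=l=0$, this function is the kernel of $D_nL_T^+(D_lL_T^-)^*$. That operator has rank at most $4^{\min(n,l)}$ and norm at most $C2^{-n-l}$. The $L^2$ norm of a kernel is the Hilbert--Schmidt norm of its operator, so
$$\|H_T^{n,l}\|_{L^2(U\times V)}\le C\,2^{\min(n,l)}\,2^{-n-l}=C\,2^{-N}.$$

Let $d>2$, and let $\sigma$ be a finite measure on $U\times V$ that gives mass at most $r^d$ to each ball of radius $r$. The function $H_T^{n,l}$ is constant on each product of two squares of generation $N$. Such a product has volume comparable to $2^{-4N}$ and $\sigma$-measure at most $C2^{-dN}$. Hence
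$$\|H_T^{n,l}\|^2_{L^2(\sigma)}\le C\,2^{(4-d)N}\,\|H_T^{n,l}\|^2_{L^2(U\times V)}\le C\,2^{(2-d)N}.$$
Since $H_T$ is continuous, the sums $\sum_{n,l\le N}H_T^{n,l}=(P_N\otimes P_N)H_T$ converge to $H_T$ at every point. By Fatou's lemma,
$$\|H_T\|_{L^2(\sigma)}\le\sum_{n,l\ge0}\|H_T^{n,l}\|_{L^2(\sigma)} .$$
The series is dominated, uniformly in $T$, by the convergent series $C\sum_N(2N+1)2^{(2-d)N/2}$. Each of its terms tends to $0$ by Step 2.

{\em Therefore $H_T\to0$ in $L^2(\sigma)$, for all $j$ and $k$.}
\end{description}

Let $\mathcal E$ be the set of $(p,q)\in U\times V$ with $p\ne q$ for which $\Dir(p,q)$ is not dense. It is a Borel set, since the condition that $\Dir(p,q)$ meets a given open set is open. Suppose that $\dim\mathcal E>2$. Frostman's lemma \cite[Theorem 8.8]{Mat} gives a nonzero measure $\sigma$ as in Step 3, carried by $\mathcal E$.

By Step 3 and a diagonal extraction, there are a point $(p,q)\in\mathcal E$ and a sequence $T\to\infty$ along which $H_T(p,q)\to0$ for all $j,k$. As $\kappa_T$ is bounded below, the measures $\nu_T^{p,q}/\kappa_T$ converge weakly to the uniform probability on $(\R/2\pi\Z)^2$.

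On the other hand, suppose that $\psi_T(R_{-\theta}v_\gamma)\ne0$. Then the angle between $v_\gamma$ and the direction $\theta$ is acute, and its sine is at most $2\delta/(T\dist(p,q))$. So $\nu_T^{p,q}$ is supported within distance $O(1/T)$ of $\Dir(p,q)$. This set must then be dense, contrary to $(p,q)\in\mathcal E$.
\end{proof}

The second ingredient exploits the fact that the concurrence of three geodesics is a constraint. This fact is used in \cite{GK} by perturbing the metric. Here we move the endpoints.

\begin{prop}\label{prop-thin}
Let $\S$ be a flat surface. Outside a set of pairs $(O,A)$ of Hausdorff dimension at most $2$, the following holds. For every $B\in\S\setminus\{O,A\}$, the geodesics from $O$ to $A$ that pass through $B$ contribute a nowhere dense subset of the product of the two circles of directions.
\end{prop}

\begin{proof}
Fix a countable oriented Euclidean atlas of $\S^\circ$. Its transition maps generate a countable group $\Gamma$ of isometries of $\R^2$. We may restrict $O$ and $A$ to two given charts, with coordinates $x$ and $y$.

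\begin{description}
\item[Step 1] {\em The exceptional pairs.}

For $g=(g_1,g_2)\in\Gamma^2$ and $g_1x\ne g_2y$, let $\ell_g(x,y)$ be the oriented line from $g_1x$ to $g_2y$. Let $n_g(x,y)$ be its left unit normal. Consider the maps $\beta(x,y)$ of the following two kinds:
\begin{itemize}
\item the intersection point of $\ell_g(x,y)$ and $\ell_{g'}(x,y)$, where these lines are defined and not parallel;
\item the point $(1-\tau)g_1x+\tau g_2y$, with $\tau\in\Q$.
\end{itemize}
The functions
$$F_{\beta,g}(x,y)=\langle n_g(x,y),\,\beta(x,y)-g_1x\rangle$$
form a countable family, and each is smooth on an open subset of $\R^4$. For two of them, $F$ and $F'$, the set $\{F=F'=0,\ dF\wedge dF'\ne0\}$ is empty or a submanifold of dimension $2$. We discard all these sets.

{\em At each remaining pair $(O,A)$, there is $\eta\in\R^4$ such that every $F_{\beta,g}$ vanishing at $(O,A)$ has its gradient there in $\R\eta$.}

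\item[Step 2] {\em A linear constraint on the geodesics through $B$.}

Fix such a pair and a point $B\in\S^\circ\setminus\{O,A\}$; points of $\Sigma$ block nothing. For each geodesic $\gamma$ from $O$ to $A$ through $B$, choose one passage through $B$ and develop $\gamma$ from a fixed chart around $B$. We get a segment $[g_1O,g_2A]$ containing $B$, for some $g\in\Gamma^2$ depending on $\gamma$.

There is a single map $\beta$ such that $\beta(O,A)$ is interior to all these segments. If two of them are not parallel, take the corresponding map of the first kind. Otherwise they lie on one line. They then share a neighbourhood of $B$ in that line, because $\dist(B,\{O,A\})>0$, and a map of the second kind will do.

For a given $\gamma$, write $\beta(O,A)=(1-t)g_1O+tg_2A$ with $0<t<1$. Since $n_g$ is orthogonal to $g_2y-g_1x$, we have identically
$$F_{\beta,g}(x,y)=\langle n_g(x,y),\,\beta(x,y)-(1-t)g_1x-tg_2y\rangle .$$
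The second factor vanishes at $(O,A)$. Let $n=n_g(O,A)$, and let $n_O$ and $n_A$ be the left unit normals of $\gamma$ at its ends, read in the charts of $O$ and $A$. Let $J:\R^2\to\R^4$ be the transpose of the derivative of $\beta$ at $(O,A)$. Then $F_{\beta,g}$ vanishes at $(O,A)$, with gradient $Jn-((1-t)n_O,tn_A)$. By Step 1,
\begin{equation}\label{eq-line}
\big((1-t)\,n_O,\ t\,n_A\big)\in Jn+\R\eta .
\end{equation}

{\em In this relation, $J$ and $\eta$ are the same for all geodesics through $B$.}

\item[Step 3] {\em The solutions of \eqref{eq-line} have dimension at most $1$.}

Let $\Lambda$ be the set of triples of unit vectors $(n,n_O,n_A)$ satisfying \eqref{eq-line} for some $t\in(0,1)$. It is semialgebraic. We claim that each $n$ occurs in at most two triples.

The left side of \eqref{eq-line} is a unit vector for the norm $|\xi_1|+|\xi_2|$ on $\R^2\times\R^2$, and both of its components are nonzero. Three triples with the same $n$ would give three distinct collinear vectors of this type. One would be a strict convex combination of the other two. The triangle inequality would then be an equality in both components. So the three vectors would have the same $n_O$ and the same $n_A$, a contradiction.

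Thus $\dim\Lambda\le1$. Its projection to the pairs $(n_O,n_A)$ is a semialgebraic set of dimension at most $1$, and so is nowhere dense.\qedhere
\end{description}
\end{proof}

We now answer Monteil's question.

\begin{prop}\label{prop-pure}
Every purely periodic translation surface is a torus branched covering.
\end{prop}

\begin{proof}
Let $\S$ be purely periodic. We forget its removable singularities and assume that its genus is at least $2$. For a translation surface $\S'$, let $W(\S')\subset H_1(\S',\Q)$ be the span of its closed regular geodesics.

\begin{description}
\item[Step 1] {\em After a linear change of coordinates, $\hol(W(\S))=\Q^2$.}

This is \cite[Theorem 1]{Mo3}. We recall the argument in cohomological form. For a closed curve $\gamma$, let $\gamma^*\in H^1(\S,\Z)$ count the crossings of $\gamma$ from right to left. Normalize the sign of the intersection form on $H^1(\S,\Q)$ by $\alpha\cdot\gamma^*=\alpha(\gamma)$. On $H^1(\S,\R)=H^1(\S,\Q)\otimes\R$, define a $\Q$-bilinear map with values in $\R\otimes_\Q\R$ by
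$$[\alpha\otimes s,\alpha'\otimes t]=(\alpha\cdot\alpha')\,s\otimes t .$$
Exchanging the two arguments exchanges the tensor factors and changes the sign.

Let $v$ be the holonomy of a closed regular geodesic, and let $c_v=\det(v,\hol(\cdot))\in H^1(\S,\R)$. The cylinders parallel to $v$ fill $\S$. They have heights $h_i$ and core curves $\gamma_i$ with $\hol(\gamma_i)=r_iv$, where $r_i\in\Q_{>0}$. Hence $c_v=\sum_i\gamma_i^*\otimes|v|h_i$. If $v'$ is another such holonomy,
$$[c_{v'},c_v]=\sum_i r_i\det(v',v)\otimes|v|h_i=\det(v',v)\otimes\area(\S).$$
Exchanging $v$ and $v'$ gives $\det(v,v')\otimes\area(\S)=\area(\S)\otimes\det(v,v')$. This means that $\det(v,v')\in\Q\area(\S)$.

By Proposition \ref{prop-known}(c), two of these holonomies form a positive basis of $\R^2$. By Cramer's rule, all the others have rational coordinates in this basis. We use $GL^+(2,\R)$ to make it the standard basis.

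\item[Step 2] {\em Let $\LL$ be the orbit closure of $\S$. No nonzero class in the fibre $E_\S$ vanishes on $W(\S)$.}

Cylinders persist under small deformations. So $W(\S')\subset W(\S'')$ for all $\S''$ near $\S'$, under the local identification of the homology groups. Let $\LL'$ be the set of points of $\LL$ where $\dim W$ is maximal, with the self-crossing locus of $\LL$ removed. It is nonempty, open in $\LL$ and invariant. It contains $\S$, since the orbit of $\S$ is dense. Over $\LL'$, the spaces $W$ form a flat subbundle.

By Proposition \ref{prop-closure}(a), $\LL\setminus\LL'$ is a finite union of affine invariant submanifolds of smaller dimension. Its real codimension is therefore at least $2$. Hence $\LL'$ is connected, and its orbifold fundamental group surjects onto that of the immersed orbifold $\LL$. So every flat subbundle of $E$ over $\LL'$ extends over $\LL$.

The classes of $E$ that vanish on $W$ form such a subbundle. It is proper, because closed geodesics have nonzero holonomy. By Proposition \ref{prop-closure}(b), it is zero.

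\item[Step 3] {\em All absolute periods are rational.}

The surface $\S$ has a decomposition into cylinders with commensurable widths. So $k(\LL)=\Q$ by Proposition \ref{prop-closure}(c). The restriction map
$$E_\S\longrightarrow\operatorname{Hom}_\Q(W(\S),\mathbb C)$$
is thus defined over $\Q$. It is injective by Step 2, so a class with rational image is rational. By Step 1, this applies to both coordinates of $\hol$. Hence $\hol(H_1(\S,\Z))$ is a finitely generated subgroup of $\Q^2$ that spans the plane. It is a lattice.\qedhere
\end{description}
\end{proof}

\begin{thm}\label{th-main}
For a flat surface $\S$, the following are equivalent:
\begin{enumerate}
\item $\S$ has the finite blocking property;
\item the set of blocked pairs has Hausdorff dimension greater than $2$ in $\S\times\S$;
\item $\S$ is rational and $\hS$ is purely periodic;
\item $\S$ is rational and $\hS$ is a torus branched covering.
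\end{enumerate}
The number $2$ cannot be lowered.
\end{thm}

\begin{proof}
Proposition \ref{prop-known}(a) and Lemma \ref{lem-cover} give $4\Rightarrow1$ and $4\Rightarrow3$. Proposition \ref{prop-pure} gives $3\Rightarrow4$, and $1\Rightarrow2$ is obvious. It remains to prove $2\Rightarrow4$.

Suppose that $\S$ is irrational. Discard the pairs with a point in $\Sigma$ and the exceptional pairs of Propositions \ref{prop-dense} and \ref{prop-thin}. Together they have dimension at most $2$. If a remaining pair $(O,A)$ were blocked, the dense set $\Dir(O,A)$ would be a finite union of nowhere dense sets, which is impossible. So assertion 2 forces $\S$ to be rational.

By Lemma \ref{lem-cover}, the blocked pairs of $\hS$ then have dimension greater than $2$. The pairs listed in Proposition \ref{prop-known}(b) have dimension $2$, so $\hS$ is a torus branched covering.

For the last sentence, take a translation surface of genus two that is not a torus branched covering, with hyperelliptic involution $\iota$. If $\iota(O)\ne O$, then $\iota$ reverses each geodesic from $O$ to $\iota(O)$. The six fixed points of $\iota$ therefore block this pair \cite[Lemma 3.1]{AW}. These pairs form a set of dimension $2$.
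\end{proof}

\section{Some applications}

\begin{thm}\label{th-polygon}
In an irrational polygon, the blocked pairs form a set of Hausdorff dimension at most $2$. A simply connected polygon has the finite blocking property if and only if it is tiled, by reflections, with copies of a rectangle, of a triangle with angles $(\frac\pi4,\frac\pi4,\frac\pi2)$, or of a triangle with angles $(\frac\pi6,\frac\pi3,\frac\pi2)$.
\end{thm}

\begin{proof}
For the first sentence, apply Theorem \ref{th-main} to the double and use Lemma \ref{lem-cover}. It follows that a polygon with the finite blocking property is rational. The tiled polygons of the statement are rational too. Among simply connected rational polygons, they are exactly those in which all pairs are blocked, by \cite[Theorem 1.1]{AW}.
\end{proof}

\begin{thm}\label{th-light}
In an irrational polygon or flat surface, for almost every point $O$, the points $A$ such that $(O,A)$ is blocked form a set of Hausdorff dimension $0$. In particular, so do the points that $O$ does not illuminate.
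\end{thm}

\begin{proof}
Let $\mathcal B$ be the set of blocked pairs and let $\mathcal B_O$ be its slice above $O$. For $s>0$, the slicing inequality for Hausdorff measures \cite[Theorem 7.7]{Mat} gives, in charts,
$$\int^*\mathcal H^s(\mathcal B_O)\,dO\le C\,\mathcal H^{2+s}(\mathcal B).$$
The right side is zero by Theorems \ref{th-main} and \ref{th-polygon}. Let $s$ run through a sequence tending to $0$. Finally, a pair joined by no trajectory is blocked by the empty set.
\end{proof}

\section*{Conclusion}

The finite blocking property is now classified for all flat surfaces and polygons. As noted in the conclusion of \cite{Mo2}, Proposition \ref{prop-pure} also makes the nine conditions listed there equivalent.

The example that attains dimension $2$ is rational, and we have not shown that this bound is sharp among irrational surfaces. The rational results of \cite{AW,Wo} suggest that it is not:
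\begin{center}
Does an irrational polygon have only finitely many blocked pairs?
\end{center}
Our method stops at dimension $2$, where the series in Step 3 of Proposition \ref{prop-dense} diverges. In particular, we do not obtain Theorem \ref{th-light} for every $O$. Any bound smaller than $2$ would show that every irrational polygon is entirely illuminated from almost every point, and so would answer Klee's question \cite{Kl} for these polygons.

\section{Appendix}

For the double of a triangle, the next theorem is the main result of \cite{OA}. Under a Sobolev regularity assumption on $f$, it is \cite[Corollary 4.2]{FM}. We follow the plan of these papers, which is to show that each mode of $f$ is parallel. A logarithmic cutoff in $\rho_T$ replaces the two passages to weak limits of \cite{OA}.

\begin{thm}\label{th-ergodic}
Let $\S$ be an irrational flat surface. If $f\in L^2(M)$ satisfies $Xf=0$ in the sense of distributions, then $f$ is constant.
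\end{thm}

\begin{proof}\
\begin{description}
\item[Step 1] {\em Reduction to a bounded invariant function.}

Fix $s$. Let $\zeta$ be a test function supported in the open set of full measure where $z+(s,0)$ is defined. Its images under the geodesic flow, for times between $0$ and $s$, are test functions. Their pairing with $f$ has zero time derivative. Hence $f(z+(s,0))=f(z)$ for almost every $z$. This invariance is all we use below. It passes to bounded functions of $f$, so we may assume that $f$ is real and $|f|\le1$.

\item[Step 2] {\em Approximation by functions of small energy.}

Fix $0<\varepsilon<1/2$. Use the operator $G_T$ of Subsection \ref{sub-analysis} with $\delta=\varepsilon^2/2$. Let $w=(s,r)$ satisfy $|w|_T<\delta$. Then $|r|<\delta/T$. By \eqref{eq-add} and Step 1, $f(z+w)=f(z+(0,r))$ for almost every $z\in\Omega_T$.

The operators $f\mapsto f(\cdot+(0,r))$ are isometries of $L^2(M)$. They tend strongly to the identity as $r\to0$, as one checks on continuous functions with compact support. So Lemma \ref{lem-smooth} gives
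\begin{equation}\label{eq-small}
\|G_Tf-f\|_{L^2(\Omega_T)}+\|\nabla_TG_Tf\|_{L^2(\Omega_T)}\xrightarrow[T\to\infty]{}0 .
\end{equation}

Put $\lambda=\log(1/\varepsilon)$. Let $\chi$ equal $0$ where $\rho_T\le\varepsilon^2$, equal $1$ where $\rho_T\ge\varepsilon$, and equal $\lambda^{-1}\log(\rho_T/\varepsilon^2)$ in between. By Lemma \ref{lem-rho},
$$\|\nabla_T\chi\|^2\le\frac1{\lambda^2}\int_{\{\varepsilon^2<\rho_T<\varepsilon\}}\frac{d\mu}{\rho_T^2}
\le\frac1{\lambda^2}\Big(\pi\Theta+2\int_{\varepsilon^2}^{\varepsilon}\frac{\pi\Theta\,t^2}{t^3}\,dt\Big)=\frac{\pi\Theta(1+2\lambda)}{\lambda^2}.$$
The function $u=\chi\,G_Tf$ has compact support, and $|G_Tf|\le1$. With \eqref{eq-small} and Lemma \ref{lem-rho}, we get
$$\limsup_{T\to\infty}\|\nabla_Tu\|^2\le\frac{\pi\Theta(1+2\lambda)}{\lambda^2},\qquad \limsup_{T\to\infty}\|u-f\|^2\le\pi\Theta\varepsilon^2 .$$
Both bounds tend to $0$ with $\varepsilon$.

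{\em So there are compactly supported functions $u^{(n)}$ and numbers $T_n$ such that $u^{(n)}\to f$ and $\nabla_{T_n}u^{(n)}\to0$ in $L^2$.}

\item[Step 3] {\em The modes of $f$ are parallel.}

By Lemma \ref{lem-energy}, $\nabla u^{(n)}_j\to0$ for each $j$. Hence $\nabla f_j=0$, and $f_j$ is a constant multiple of $e^{ij\theta}$ in each connected chart. In other words, $f_j$ is invariant under parallel transport. In particular $f_0$ is constant.

Let $j\ne0$. Since $\S$ is irrational, the transport along some loop is a rotation by an angle $\alpha$ with $e^{ij\alpha}\ne1$. Then $f_j=e^{ij\alpha}f_j$, so $f_j=0$. Thus $f=f_0$.\qedhere
\end{description}
\end{proof}

\end{document}
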